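\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\scalar}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{The multi-bubble isoperimetric inequality\\ for up to $n$ bubbles in $\R^n$ and $\Sp^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Sullivan conjectured that the standard bubble is the unique way to enclose and separate $k\le n+1$ given volumes in $\R^n$ with least perimeter, and the same is expected on $\Sp^n$. The infinitesimal form of this statement is known to follow from a Brascamp--Lieb type inequality with boundary terms. For the global form with $k\le n$, Milman and Neeman reached $k\le5$. We prove the conjecture, including uniqueness, on both spaces for all $k\le n$. Starting from their theorem that minimizers are spherical Voronoi clusters, we deform a minimizer to a standard bubble, and allow new interfaces to open at its singularities. The divergence identity underlying Reilly's formula shows that the deformed clusters are stationary for a weighted perimeter. The weights of the new interfaces are lengths of diagonals of convex polytopes with unit edges. Using the classification of polytopes with regular simplicial facets, we show that opening these interfaces would save area.
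\end{abstract}

\section{Introduction}

In this paper $(M,g)$ is either Euclidean space $\R^n$ or the unit sphere $\Sp^n\subset\R^{n+1}$, with $n\ge2$, and $K\in\{0,1\}$ is its curvature. A \emph{$q$-cluster} $\Omega=(\Omega_1,\dots,\Omega_q)$ is a partition of $M$, up to null sets, into sets of finite perimeter and positive volume, of which the first $q-1$ (the bubbles) have finite volume. Its volume and perimeter are:
\[
V(\Omega):=(|\Omega_1|,\dots,|\Omega_{q-1}|)~,\qquad \Per(\Omega):=\frac12\sum_{i=1}^q\Per(\Omega_i)~.
\]
A cluster is \emph{minimizing} if it has least perimeter among all clusters of the same volume. Minimizers exist, and their bubbles are bounded \cite{Almgren,Maggi}.

For $q\le n+2$, consider the partition of $\Sp^n$ into the Voronoi cells of $q$ equidistant points. Its images under M\"obius transformations are the \emph{standard bubbles} on $\Sp^n$, and their stereographic projections from a point of the last cell are the standard bubbles in $\R^n$. Up to isometry there is exactly one of each volume \cite{Montesinos,MNStructure}. The multi-bubble conjecture, posed for $\R^n$ by Sullivan \cite{SullivanMorgan}, asserts that these are the only minimizers.

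Kolesnikov and Milman \cite{KM} obtained Brascamp--Lieb type inequalities on manifolds with boundary by dualizing Reilly's formula \cite{Reilly}. Much of the interest in such inequalities comes from global questions of isoperimetric or Brunn--Minkowski type. Proofs have recently been announced for two of these, the Kannan--Lov\'asz--Simonovits conjecture (see \cite{BKL}) and the logarithmic Brunn--Minkowski conjecture \cite{LogBM}. The multi-bubble conjecture is another. Milman and Xu \cite{MilmanXu} proved a Brascamp--Lieb inequality for partitions, in which the triple junctions act as the boundary, and deduced that standard bubbles are stable. Our subject is their global minimality. We will not use the inequalities of \cite{KM} themselves, but the identity beneath them:
\begin{equation}\label{eq:Bochner}
\dv\big((\Delta u)\,g-\nabla^2u\big)=-\Ric\,\nabla u~.
\end{equation}
Integrating (\ref{eq:Bochner}) against $\nabla u$ gives Reilly's formula. We apply it instead to a non-smooth function $u$ whose creases are the interfaces of a cluster.

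\medskip
Let $\cH$ be the $(n+2)$-dimensional space of functions:
\[
f(x)=\scalar{c,x}+\kappa\quad\text{on }\Sp^n~,\qquad f(x)=\frac\kappa2|x|^2+\scalar{c,x}+b\quad\text{on }\R^n~.
\]
We write $c(f)$ and $\kappa(f)$ for the coefficients. The space $\cH$ carries a Lorentzian form, given by $B(f,f)=|c|^2-\kappa^2$ and $B(f,f)=|c|^2-2\kappa b$ respectively. At every point of $M$:
\begin{equation}\label{eq:H}
\nabla^2f=(\kappa(f)-Kf)\,g~,\qquad B(f,h)=\scalar{\nabla f,\nabla h}-\kappa(f)h-\kappa(h)f+Kfh~.
\end{equation}

A \emph{Voronoi system} is a tuple $f=(f_1,\dots,f_q)\in\cH^q$ with $f_q=0$; when $M=\R^n$ we also require $\kappa(f_i)>0$ for $i<q$. Put $\kappa_i=\kappa(f_i)$, $f_{ij}=f_i-f_j$ and $\kappa_{ij}=\kappa_i-\kappa_j$. The \emph{active set} $I(p)$ consists of the indices $i$ minimizing $f_i(p)$. The cells and interfaces of the system are:
\[
\Omega_i:=\{p: I(p)=\{i\}\}~,\qquad \Sigma_{ij}:=\{p:I(p)=\{i,j\}\}~.
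\]
We say that $i\ne j$ \emph{touch} if both are active at some point $p$. In that case (\ref{eq:H}) gives:
\begin{equation}\label{eq:w}
w_{ij}:=\sqrt{B(f_{ij},f_{ij})}=|\nabla f_i(p)-\nabla f_j(p)|~.
\end{equation}
The system is \emph{non-degenerate} if at each point $p$ the gradients $\nabla f_i(p)$, $i\in I(p)$, are distinct and no three are collinear. Sums over $i<j$ always run over touching pairs. Our main tool concerns the quantity:
\[
\F(f):=\sum_{i<j}w_{ij}|\Sigma_{ij}|-(n-1)\sum_{i<q}\kappa_i|\Omega_i|~.
\]

\begin{thm}[Weighted Variation Formulas]\label{thm:var}
\leavevmode
\begin{enumerate}
\item If $f$ is a non-degenerate Voronoi system, then for every smooth compactly supported vector field $X$:
\[
\sum_{i<j}w_{ij}\int_{\Sigma_{ij}}\dv_{\Sigma_{ij}}X=(n-1)\sum_{i<q}\kappa_i\int_{\Omega_i}\dv X~.
\]
\item Along a $C^1$ family $f^t$ of non-degenerate Voronoi systems in which the $\kappa_i$ are constant:
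\[
\frac{d}{dt}\F(f^t)=\sum_{i<j}\frac{dw_{ij}}{dt}\,|\Sigma^t_{ij}|~.
\]
\end{enumerate}
\end{thm}

The second formula remains valid when interfaces appear or disappear. With its help we obtain in Section \ref{sec:main} our main result:

\begin{thm}[Multi-Bubble Isoperimetric Inequality]\label{thm:main}
Let $n\ge2$ and $2\le q\le n+1$. Every minimizing $q$-cluster in $\R^n$ or $\Sp^n$ is a standard bubble, up to null sets.
\end{thm}

Thus any cluster of at most $n$ bubbles has at least the perimeter of the standard bubble of the same volume, with equality only if the two are congruent. To our knowledge this was previously available only for $q\le6$, and without uniqueness in $\R^n$ when $q=6$ \cite{MNStructure,MNPlateau}. Subsection \ref{subsec:known} describes the earlier work and what we take from it.

Here is the idea of the proof. By the structure theorem of Milman and Neeman \cite{MNStructure}, a minimizer comes from a Voronoi system with $w_{ij}=1$ on every non-empty interface. It is standard precisely when $B(f_{ij},f_{ij})=1$ for \emph{all} $i\ne j$. Following \cite{MNPlateau}, we move all of these numbers linearly towards $1$. New interfaces may then open at the singularities of the cluster. A new interface with $w_{ij}>1$ works in our favor twice: it makes $\F$ decrease, and it is overcounted by $\F$. One with $w_{ij}<1$ works against us, but we show that the former kind always dominates. Minimality therefore forbids new interfaces, all the way to the end of the deformation. Since all interfaces are present at the end, they were all present at the start.

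\begin{rem}
The conjecture also includes the value $q=n+2$, which we do not settle. There a minimizer is not known to have a hyperplane of symmetry, and both the structure theorem and our argument need one.
\end{rem}

\section{Weighted Variation Formulas and Other Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $|\cdot|$ for the Hausdorff measure of the appropriate dimension, and omit this measure from integrals. The unit normal to $\Sigma_{ij}$ pointing out of $\Omega_i$ is $\nu_{ij}=\nabla f_{ij}/w_{ij}$. The triple junctions are $\Sigma_{ijl}:=\{p:I(p)=\{i,j,l\}\}$. We set:
\[
E:=\Big\{a\in\R^q:\sum_ia_i=0\Big\}~,\qquad f_a:=\sum_ia_if_i\quad(a\in E)~.
\]
For $p\in M$, let $\omega_p\in\cH$ be $1-\scalar{p,x}$ on $\Sp^n$ and $|x-p|^2/2$ on $\R^n$. An element of $\cH$ which vanishes at $p$ together with its gradient is a multiple of $\omega_p$, and so does not change sign. Consequently:
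\begin{equation}\label{eq:distinct}
\text{if $\Omega_i,\Omega_j\neq\emptyset$ and $i,j$ touch, then $w_{ij}>0$.}
\end{equation}

M\"obius transformations of $\Sp^n$ act on $\cH$, by composition followed by multiplication by a positive conformal factor, as the group of time-orientation preserving isometries of $B$. In the same way, stereographic projection identifies the two versions of $(\cH,B)$. If $B(f_{ij},f_{ij})=1$ for all $i\ne j$, then $B(f_a,f_a)=|a|^2/2$ on $E$. By Witt's theorem any two such systems on $\Sp^n$ are M\"obius equivalent, and one of them defines the Voronoi cells of equidistant points. So in either space such a system defines a standard bubble, and all of its interfaces are non-empty.

\subsection{Proof of the Weighted Variation Formulas}

\begin{lem}\label{lem:cont}
Let $f$ be non-degenerate. All nearby systems are non-degenerate, and their touching pairs also touch for $f$. The integral over $\Sigma_{ij}$ of a continuous function of $(x,\nu_{ij}(x))$ is continuous at $f$. The volumes are $C^1$ near $f$, with derivative in the direction $\dot f$ given by:
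\begin{equation}\label{eq:dV}
|\Omega_i|\dot{}=-\sum_{j\ne i}\int_{\Sigma_{ij}}\frac{\dot f_{ij}}{w_{ij}}~,\qquad i<q~.
\end{equation}
\end{lem}

\begin{proof}
For systems near $f$, the points with two or more active indices lie in a fixed compact set. By compactness, their active sets are contained in active sets of $f$. The mutual distances of the active gradients are the numbers $w_{ij}$, which vary continuously. This gives the first assertion.

The set $T$ of points with at least three active indices for $f$ is compact, and lies in finitely many submanifolds of codimension two. For a touching pair, $\{f_{ij}=0\}$ is a sphere or hyperplane varying smoothly with $f$. The indicator of $\Sigma_{ij}$ on it is continuous in $f$ at every point outside $T$, so the second assertion follows by dominated convergence.

Under a perturbation of size $\eps$, a point can change its cell only if $|f_{ij}|\le C\eps$ there for some touching pair. For $\eps<r$, such points within distance $r$ of $T$ have volume $O(r\eps)$. Elsewhere a single interface moves, with normal velocity $-\dot f_{ij}/w_{ij}$. Letting $\eps\to0$ and then $r\to0$ gives (\ref{eq:dV}), whose right-hand side is continuous in $f$.
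\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:var}]
The function $u:=\min_if_i$ is Lipschitz and compactly supported. Let $\kappa$ denote the function equal to $\kappa_i$ on $\Omega_i$, and let $\sigma_{ij}$ be the area measure on $\Sigma_{ij}$. By (\ref{eq:H}), in the sense of distributions:
\begin{equation}\label{eq:Hess}
\nabla^2u=(\kappa-Ku)\,g-\sum_{i<j}w_{ij}\,\nu_{ij}\otimes\nu_{ij}\;\sigma_{ij}~.
\end{equation}
Therefore:
\[
(\Delta u)g-\nabla^2u=(n-1)(\kappa-Ku)\,g-\sum_{i<j}w_{ij}\,(g-\nu_{ij}\otimes\nu_{ij})\,\sigma_{ij}~.
\]
The linear identity (\ref{eq:Bochner}) holds for distributions. As $\Ric=(n-1)Kg$, the terms containing $K$ cancel, and testing against $X$ gives (1).

Integrating the trace of (\ref{eq:Hess}) gives $\sum_{i<j} w_{ij}|\Sigma_{ij}|=n\sum_{i<q}\kappa_i|\Omega_i|-nK\int_Mu$, so that:
\[
\F=\sum_{i<q}\kappa_i|\Omega_i|-nK\int_Mu~.
\]
Since $\kappa(\dot f_i)=0$, we have $\Delta\dot f_i=-nK\dot f_i$. By (\ref{eq:dV}) and the divergence theorem:
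\[
\dot\F=-\sum_{i<j}\int_{\Sigma_{ij}}\frac{\kappa_{ij}\dot f_{ij}}{w_{ij}}+\sum_{i<q}\int_{\Omega_i}\Delta\dot f_i
=\sum_{i<j}\int_{\Sigma_{ij}}\frac{\scalar{\nabla f_{ij},\nabla\dot f_{ij}}-\kappa_{ij}\dot f_{ij}}{w_{ij}}~.
\]
By (\ref{eq:H}), the last numerator equals $B(f_{ij},\dot f_{ij})=w_{ij}\dot w_{ij}$. This is (2).
\end{proof}

\subsection{Minimizing Clusters}

Call a Voronoi system \emph{minimizing} if its cells form a minimizing cluster and $w_{ij}=1$ whenever $\Sigma_{ij}\ne\emptyset$. The following is the Spherical Voronoi Structure Theorem of \cite{MNStructure}. Its Euclidean case is stated there in terms of stereographic projection.

\begin{thm}[Milman--Neeman]\label{thm:MN}
Let $n\geq 2$ and $2\le q\le n+1$. After modification on null sets, the cells of a minimizing $q$-cluster in $\R^n$ or $\Sp^n$ are the cells of a minimizing Voronoi system, and all $q$ of them are connected.
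\end{thm}

We also need two classical facts about minimizing clusters. See \cite[Chapter 30]{Maggi}, \cite{Taylor,CES}, and the summary for both spaces in \cite{MNStructure}.
\begin{itemize}
\item[(R1)] (Infiltration.) A cell with Lebesgue density zero at $p$ has measure zero in some neighborhood of $p$.
\item[(R2)] (Plateau's laws.) Blow-ups, and their iterates, are conical partitions which minimize perimeter under compactly supported changes, without volume constraints. If such a partition is a product with a Euclidean factor, its cross-section is minimizing too. In $\R^2$ such a partition has at most three sectors. In $\R^3$, by Taylor's theorem, its boundary (if non-empty) is a plane, three half-planes, or the cone over the edges of a regular tetrahedron.
\end{itemize}

Finally, we recall the second variation formula \cite{HMRR,MNGauss,MNStructure}. Let $f$ be a minimizing system. Let $X$ be a smooth compactly supported field with flow $\psi_s$, such that the active gradients are affinely independent at every point of its support. There the closures of the interfaces are manifolds with corners, and:
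\begin{equation}\label{eq:second}
\frac{d^2}{ds^2}\Big|_{s=0}\Big(\Per(\psi_s\Omega)-(n-1)\sum_{i<q}\kappa_i|\psi_s\Omega_i|\Big)=\sum_{i<j}Q_{ij}(\varphi_{ij},\varphi_{ij})~,
\end{equation}
where $\varphi_{ij}=\scalar{X,\nu_{ij}}$ and, with gradients taken along $\Sigma_{ij}$:
\[
Q_{ij}(\varphi,\eta):=\int_{\Sigma_{ij}}\Big(\scalar{\nabla\varphi,\nabla\eta}-(n-1)(K+\kappa_{ij}^2)\varphi\eta\Big)-\sum_{l\ne i,j}\frac{\kappa_{il}+\kappa_{jl}}{\sqrt3}\int_{\Sigma_{ijl}}\varphi\eta~.
\]
Here all principal curvatures of $\Sigma_{ij}$ equal $\kappa_{ij}$, and its outer conormal along $\Sigma_{ijl}$ is $(\nu_{il}+\nu_{jl})/\sqrt3$.

\subsection{Diagonals of Deltatopes}

A \emph{deltatope} is a convex polytope all of whose facets are regular simplices with unit edges. We use the classification of R.~Blind \cite{Blind} (see also Sullivan \cite{SullivanDelta}, who studied the soap films dual to these polytopes).

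\begin{thm}[Blind]\label{thm:Blind}
A deltatope of dimension $d\ge4$ is a simplex, a cross-polytope or a bipyramid over a simplex, or else $d=4$ and it is the $600$-cell or the bipyramid over a regular icosahedron.
\end{thm}

Let $P\subset\R^d$, $d\geq 2$, be a $d$-dimensional polytope with vertices $(v_l)_{l\in I}$. We call $\{i,j\}$ a \emph{diagonal} if $(v_i+v_j)/2$ is an interior point of $P$. For a diagonal and $b\in\R^I$, define the $(d-1)$-dimensional volume:
\[
\alpha_{ij}(b):=\big|\{z\in\R^d:\ \scalar{v_i,z}+b_i=\scalar{v_j,z}+b_j\le\scalar{v_l,z}+b_l\ \ \forall l\in I\}\big|~.
\]
As the midpoint is interior, this set lies in a ball of radius $C|b|$. The function $\alpha_{ij}$ is positively homogeneous of degree $d-1$, and is unchanged when an affine function of $v_l$ is added to $b_l$. We put:
\[
A_{ij}(P):=\mathbb E\,\alpha_{ij}(\Gamma)~,
\]
where $\Gamma$ is a standard Gaussian vector in $\R^I$. This number is finite. It is positive, because $\alpha_{ij}>0$ near the vector with $b_i=b_j=-1$ and all other entries zero.

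\begin{prop}\label{prop:delta}
Let $P$ be a deltatope of dimension $d\ge4$ which is not a simplex, and write $w_{ij}=|v_i-v_j|$. Then, summing over the diagonals of $P$:
\[
2\sum(w_{ij}-1)A_{ij}(P)\ \ge\ \sum\Big(w_{ij}-\frac1{w_{ij}}\Big)A_{ij}(P)\ >\ 0~.
\]
\end{prop}

\begin{proof}
The first inequality is $w+1/w\ge2$. Since all proper faces are simplices, the diagonals are exactly the non-adjacent pairs. Their length is $\sqrt2$ in the cross-polytope and $\sqrt{2(d+1)/d}$ in the bipyramid over a simplex. In the $600$-cell, the edges are exactly the closest pairs of vertices. In these cases every term is positive.

It remains to treat the icosahedral bipyramid. Its vertices are $\pm u_1,\dots,\pm u_6\in\R^3$ and $\pm he_4$, where $|u_l|^2=(5+\sqrt5)/8$ and $h^2=(3-\sqrt5)/8$. The only diagonal shorter than $1$ joins the two apexes, and has $w^2-1>-1$. The diagonal joining $\pm u_1$ has $w^2-1>2$. Writing the terms of our sum as $(w_{ij}^2-1)J_{ij}$ with $J_{ij}=A_{ij}/w_{ij}$, it is enough to show that $J_{\pm u_1}\ge J_{\pm he_4}$.

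Let $\phi$ and $\Phi$ be the standard Gaussian density and distribution function. Substitute $b_i=\scalar{v_i,z'}-s$ and $b_j=\scalar{v_j,z'}-s$, where $z'=-z$. This replaces $(b_i,b_j)$ by $s$ and the component of $z'$ along $v_i-v_j$, with Jacobian $w_{ij}$. Dropping the prime:
\[
J_{ij}=\int_\R\int_{\R^d}\phi(s-\scalar{v_i,z})\,\phi(s-\scalar{v_j,z})\prod_{l\ne i,j}\Phi(s-\scalar{v_l,z})\,dz\,ds~.
\]
Fix $s$, and set $\gamma(\tau)=\phi(s-\tau)\phi(s+\tau)$ and $G(\tau)=\Phi(s-\tau)\Phi(s+\tau)$. Let $R$ be the density of the image of the measure $\prod_{l=2}^6G(\scalar{u_l,x})\,dx$ on $\R^3$ under $x\mapsto\scalar{u_1,x}$. The inner integrals in $J_{\pm u_1}$ and $J_{\pm he_4}$ are, respectively:
\[
\frac1h\int_\R G\cdot\int_\R\gamma R\qquad\text{and}\qquad\frac1h\int_\R\gamma\cdot\int_\R GR~.
\]
By Pr\'ekopa's theorem $R$ is log-concave. It is also even, and so non-increasing in $|\tau|$. On the other hand, $\Phi(x)/\phi(x)=\int_0^\infty e^{xr-r^2/2}dr$ is log-convex, so the even function $G/\gamma$ is non-decreasing in $|\tau|$. Chebyshev's inequality for the measure $\gamma\,d\tau$ shows that the first product is at least the second. Now integrate in $s$.
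\end{proof}

\section{The Multi-Bubble Inequality on $\R^n$ and $\Sp^n$}\label{sec:main}

In view of Theorem \ref{thm:MN}, our main result follows from:

\begin{thm}\label{thm:main2}
Let $n\ge2$ and $2\le q\le n+1$. Every minimizing Voronoi system satisfies $B(f_{ij},f_{ij})=1$ for all $i\ne j$.
\end{thm}

\subsection{Previously Known Cases}\label{subsec:known}

\subsubsection{Double and triple bubbles}

The case $q=2$ is the classical isoperimetric inequality. The double-bubble case $q=3$ was settled in $\R^2$ by Foisy, Alfaro, Brock, Hodges and Zimba \cite{Foisy}, on $\Sp^2$ by Masters \cite{Masters}, in $\R^3$ by Hutchings, Morgan, Ritor\'e and Ros \cite{HMRR}, and in all $\R^n$ by Reichardt \cite{Reichardt}. The triple bubble was treated in $\R^2$ by Wichiramala \cite{Wichiramala} and on $\Sp^2$ by Lawlor \cite{Lawlor}. These last two results have $q=n+2$, and are not contained in ours.

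\subsubsection{The work of Milman and Neeman}

After solving the Gaussian version of the problem \cite{MNGauss}, Milman and Neeman proved Theorem \ref{thm:MN} and deduced the conjecture for $q\le\min(5,n+1)$ \cite{MNStructure}. In \cite{MNPlateau} they reached $q=6\le n+1$, with uniqueness only on $\Sp^n$. They also treated all $q\le n+1$ under the hypothesis that the singularities of minimizers obey a higher-dimensional form of Plateau's laws, again without uniqueness in $\R^n$. That hypothesis cannot be verified by local arguments, since Brakke \cite{Brakke} showed that the cone over the codimension-two skeleton of a cube is minimizing from dimension four on.

Besides Theorem \ref{thm:MN}, we borrow two ideas from these papers. One is the interpolation of Gram matrices in Subsection \ref{subsec:path}, which is used in \cite{MNPlateau} when no new interfaces appear. The other is the use of Jacobi fields which are odd under the symmetry of the cluster; Lemma \ref{lem:index} is a version of their lower bound on the index of a minimizer. The new ingredients are the weighted functional $\F$ along the deformation, and the analysis of the new interfaces. Weights given by distances between points also occur in the paired calibrations of Lawlor and Morgan \cite{LawlorMorgan}, and Theorem \ref{thm:var}(2) is analogous to Schl\"afli's formula and to Gaussian interpolation.

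\subsection{Singularities of a Minimizer}

From now on $q\le n+1$, and $f$ is a minimizing system. In $\R^n$ we translate so that $c(f_1)=0$. In both spaces, the orthogonal complement $Y$ of the vectors $c(f_i)$, taken in $\R^n$ or $\R^{n+1}$, is then non-trivial. All the $f_i$ are invariant under the orthogonal group $O(Y)$. Fix a unit vector $e\in Y$ and set $y(x)=\scalar{e,x}$, so that $y\in\cH$ and:
\begin{equation}\label{eq:y}
\kappa(y)=0~,\qquad B(y,y)=1~,\qquad B(y,f_i)=0\quad\forall i~.
\end{equation}

For $p\in M$ define the polytope:
\[
P_p:=\conv\{\nabla f_i(p):i\in I(p)\}\subset T_pM~.
\]
By (\ref{eq:w}), it is determined up to isometry by $I=I(p)$, and we also denote it by $P_I$.

\begin{lem}\label{lem:local}
The points $\nabla f_i(p)$, $i\in I(p)$, are distinct, and each is a vertex of $P_p$. The edges of $P_p$ have length $1$, and its faces of dimension at most $3$ are simplices. In particular, $f$ is non-degenerate.
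\end{lem}

\begin{proof}
The points are distinct by (\ref{eq:distinct}). Let $\pi(x)=x-y(x)e$ on $\Sp^n$, and $\pi(x)=(x-y(x)e,|x|^2)$ on $\R^n$. This map is a homeomorphism from each half $\{\pm y\ge0\}$ onto a convex set, and every $f_l$ is an affine function of $\pi$. If $i\in I(p)$, the segment from $\pi(p)$ to a point of $\pi(\Omega_i)$ lies in $\pi(\Omega_i)$, except perhaps for its initial point. Hence $p$ is in the closure of the open set $\Omega_i$, and by (R1) this cell does not have density zero at $p$. Its blow-up is contained in the cone of vectors $z$ for which $\scalar{\nabla f_l(p),z}$, $l\in I(p)$, is minimized at $l=i$. So this cone has non-empty interior, which means that $\nabla f_i(p)$ is a vertex.

The blow-up of the cluster at $p$ is thus the (inner) normal fan of $P_p$. Suppose that $i,j$ span an edge, and choose $z$ for which they are the only minimizers. For small $r>0$, only $i$ and $j$ are active in a ball of radius $\eps r$ around $\exp_p(rz)$, and $f_{ij}$ changes sign in this ball. So $\Sigma_{ij}\ne\emptyset$ and $w_{ij}=1$. Blowing up again, in the relative interior of the normal cone of a face $F$, gives the product of the normal fan of $F$ with a Euclidean space. By (R2), $F$ is a simplex if $\dim F\le3$.
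\end{proof}

Let $L_I$ be the span of $\{f_{ij}:i,j\in I\}$. We call $p$ \emph{tangential} if $\omega_p\in L_{I(p)}$, and \emph{transversal} otherwise. A tangential point is determined by its active set, since $\omega_p$ vanishes only at $p$. So there are only finitely many of them. At such a point:
\begin{equation}\label{eq:tan-dim}
\dim P_p=\dim L_{I(p)}-1\le q-2\le n-1~.
\end{equation}
A point $p$ is transversal exactly when $B$ is positive definite on $L_{I(p)}$, and we then call $I(p)$ and $P_p$ transversal as well. In this case a basis of $L_{I(p)}$ extends to local coordinates at $p$, in which the cluster coincides with its blow-up. It follows that faces of transversal polytopes are transversal polytopes. Define:
\[
d:=\min\{\dim P_I:\ P_I\text{ is transversal and is not a simplex}\}~,
\]
with $d=\infty$ if there is no such polytope. By Lemma \ref{lem:local}, $d\ge4$, and transversal polytopes of dimension $d$ are deltatopes.

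Call a touching pair \emph{short} if $w_{ij}<1$, and \emph{transversal} if it is contained in a transversal active set.

\begin{lem}\label{lem:tan}
Let $\{i,j\}$ be a short pair which is not transversal, and let $i,j\in I(p)$. Then $d<\infty$, and there is a face of $P_p$ of dimension $\delta\in[d,n-1]$, with index set $J\ni i,j$, such that:
\begin{equation}\label{eq:mid-tan}
\frac{f_i+f_j}2=\sum_{l\in J}\lambda_lf_l+\beta\omega_p~,\qquad\text{where }\ \lambda_l>0~,\ \ \sum_{l\in J}\lambda_l=1~,\ \ \beta>0~.
\end{equation}
\end{lem}

\begin{proof}
The point $p$ is tangential. Let $z(x)\in T_pM$ be $x-p$ on $\R^n$, and the orthogonal projection of $x$ on $\Sp^n$. For $l\in I(p)$ we can write:
\[
f_l-f_i=\scalar{v_l,z}+\beta_l\,\omega_p=\omega_p\cdot(\scalar{v_l,\xi}+\beta_l)~,\qquad \xi:=z/\omega_p~,
\]
where the $v_l$ are the vertices of a translate of $P_p$. The map $\xi$ is an inversion or a stereographic projection, and sends punctured neighborhoods of $p$ onto neighborhoods of infinity in $T_pM$.

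Consider the polyhedron:
\[
\widehat P:=\conv\{(v_l,\beta_l):l\in I(p)\}+\R_+(0,1)\subset T_pM\times\R~.
\]
All the points $(v_l,\beta_l)$ are vertices of it. Its bounded faces project to a polyhedral subdivision of $P_p$, and its unbounded faces are the preimages of the faces of $P_p$. The indices of a bounded face are the minimizers of $\scalar{v_l,\xi}+\beta_l$ for some $\xi$. By (\ref{eq:tan-dim}), we may add to $\xi$ an arbitrarily long vector orthogonal to all the $v_l$. These indices therefore form the active set at points arbitrarily close to, but different from, $p$. Such points are transversal. Hence every cell of the subdivision is a transversal polytope.

The smallest face of $\widehat P$ containing the vertices $i$ and $j$ must then be unbounded. Their midpoint is in its relative interior, which gives (\ref{eq:mid-tan}). Let $P'$ be the corresponding face of $P_p$, and $\delta\le n-1$ its dimension. It contains a short pair, so it is not a simplex and $\delta\ge4$.

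Suppose that $\delta<d$. Then $P'$ is triangulated by regular unit simplices. Their dihedral angle $\arccos(1/\delta)$ lies strictly between $2\pi/5$ and $\pi/2$. So no $(\delta-2)$-face of the triangulation is interior to $P'$, and by convexity each belongs to at most two simplices. Any two facets of a simplex meet in a $(\delta-2)$-face, so no simplex has two neighbors. Thus $P'$ is a simplex or the union of two simplices along a facet. Neither has two vertices at distance less than $1$, a contradiction.
\end{proof}

\subsection{Changing the Volumes}

The deformation will a priori change the volumes. The next lemma allows us to restore them without increasing the functional.

\begin{lem}\label{lem:index}
There are smooth compactly supported vector fields $X_a$, linear in $a\in E$, such that the second variation on the left of (\ref{eq:second}) is negative for all $a\ne0$, and the first variation of volume $a\mapsto\delta_{X_a}V$ is an isomorphism from $E$ onto $\R^{q-1}$.
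\end{lem}

\begin{proof}
Let $N=\{y=0\}$. We first claim that the graph on $\{1,\dots,q\}$ whose edges are the pairs with $\Sigma_{ij}\cap N\ne\emptyset$ is connected. Each cell is symmetric about $N$, and by Theorem \ref{thm:MN} agrees almost everywhere with a connected open set. This open set meets $N$, and on it $f_i\le f_j$ for all $j$. Since $c(f_{ij})\perp e$ and $f_{ij}\neq0$, the function $f_{ij}$ cannot vanish on an open subset of $N$. So $\Omega_i\cap N\ne\emptyset$ for every $i$. Along $N$ all the $\nabla f_i$ are tangent to $N$. By non-degeneracy, the points of $N$ with three or more active indices lie in finitely many submanifolds of codimension two in $N$. Removing them leaves $N$ connected, and the claim follows.

Next, let $\Sigma_{ij}\neq\emptyset$. By (\ref{eq:H}) and (\ref{eq:y}), $\nabla^2y=-Kyg$, and $\scalar{\nabla y,\nu_{ij}}=\kappa_{ij}y$ on $\{f_{ij}=0\}$. Therefore:
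\[
\Delta_{\Sigma_{ij}}y=-(n-1)(K+\kappa_{ij}^2)\,y~,\qquad \Big\langle\nabla y,\frac{\nu_{il}+\nu_{jl}}{\sqrt3}\Big\rangle=\frac{\kappa_{il}+\kappa_{jl}}{\sqrt3}\,y\quad\text{on }\Sigma_{ijl}~.
\]
On $\Sigma_{ij}\cap N$, the gradient of $y$ is a unit vector tangent to $\Sigma_{ij}$. By Lemma \ref{lem:local}, the points with four or more active indices have codimension at least three in $M$. Integrating by parts on $\Sigma_{ij}\cap\{\pm y>0\}$, we find for Lipschitz $\eta$:
\[
Q_{ij}(|y|,\eta)=-2\int_{\Sigma_{ij}\cap N}\eta~.
\]
For $\eta=|y|+\eps$ this gives $Q_{ij}(\eta,\eta)=-4\eps|\Sigma_{ij}\cap N|+\eps^2Q_{ij}(1,1)$. By the claim, for small $\eps>0$:
\begin{equation}\label{eq:neg}
a\mapsto\sum_{i<j}(a_i-a_j)^2\,Q_{ij}(\eta,\eta)\quad\text{is negative definite on }E~.
\end{equation}
This persists if $|y|$ is replaced by $\sqrt{y^2+\eps'}$ with $\eps'>0$ small, and if $\eta$ is cut off outside a ball containing all the interfaces.

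Let $S$ be the compact set of points where the active gradients are affinely dependent. At such a point $\dim P_p\ge4$, so $S$ lies in finitely many spheres or affine subspaces of codimension four. The interfaces thus have area $O(r^3)$ within distance $2r$ of $S$. Multiply $\eta$ by a smooth cut-off which vanishes near $S$, equals $1$ at distance at least $2r$ from $S$, and has gradient $O(1/r)$. This changes each $Q_{ij}(\eta,\eta)$ by $o(1)$ as $r\to0$. We obtain a smooth $\eta\ge0$, compactly supported in $M\setminus S$, which satisfies (\ref{eq:neg}) and has positive integral on every non-empty interface.

Near any $p\notin S$, the equations $\scalar{W_a,\nabla f_{ij}}=a_i-a_j$, $i,j\in I(p)$, have a smooth solution $W_a$ which is linear in $a$. Glue these by a partition of unity on $M\setminus S$, and set $X_a=\eta W_a$. Then $\scalar{X_a,\nu_{ij}}=(a_i-a_j)\eta$ on $\Sigma_{ij}$, so the second variation is (\ref{eq:neg}). The first variation of $|\Omega_i|$ is $\sum_j(a_i-a_j)\int_{\Sigma_{ij}}\eta$. This is the Laplacian of a connected graph with positive weights, which is injective on $E$.
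\end{proof}

\subsection{Deformation to a Standard Bubble}\label{subsec:path}

\begin{lem}\label{lem:path}
There is a continuous family $(f^t)_{t\in[0,1]}$ of Voronoi systems, smooth for $t>0$, with $f^0=f$ and the following properties.
\begin{enumerate}
\item $\kappa(f^t_i)=\kappa_i$, $f^t_{ij}\ne0$, and $B(f^t_{ij},f^t_{ij})=(1-t)B(f_{ij},f_{ij})+t$ for all $i\ne j$.
\item As $t\to0$, $f^t_a=f_a+\sqrt t\,\scalar{Ta,x}+O(t)$ in $\cH$. Here $T:E\to Y$ is linear, and $|Ta|^2=|a|^2/2$ whenever $f_a=0$.
\item For each $t_0<1$, the family $s\mapsto f^{t_0+(1-t_0)s}$ has properties (1) and (2) relative to the system $f^{t_0}$.
\end{enumerate}
\end{lem}

\begin{proof}
On $\Sp^n$, let $E'=E$ with the Euclidean structure $\|a\|^2=|a|^2/2+\kappa(f_a)^2$. On $\R^n$, let $E'=\{a\in E:\kappa(f_a)=0\}$ with $\|a\|^2=|a|^2/2$. In both cases $\dim E'$ is less than the dimension of the ambient Euclidean space. The singular value decomposition of $a\mapsto c(f_a)$ gives an orthonormal basis $(a^m)$ of $E'$, orthonormal vectors $(e_m)$, and numbers $\sigma_m\ge0$ with $c(f_{a^m})=\sigma_me_m$. Define a linear map $c^t$ on $E'$ by:
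\[
c^t(a^m):=\sqrt{(1-t)\sigma_m^2+t}\;e_m~,\qquad\text{so that}\qquad |c^t(a)|^2=(1-t)|c(f_a)|^2+t\|a\|^2~.
\]
Let $B_t(a):=(1-t)B(f_a,f_a)+t|a|^2/2$. On $\Sp^n$, set $f^t_a=\scalar{c^t(a),x}+\kappa(f_a)$.

On $\R^n$, extend $c^t$ to $E$ by letting it vanish on $(1,0,\dots,0,-1)$, in accordance with $c(f_1)=0$. The quadratic form $B_t(a)-|c^t(a)|^2$ is affine in $t$ and vanishes on the hyperplane $E'$. It therefore equals $-2\kappa(f_a)b^t(a)$ for a unique linear form $b^t$, which is affine in $t$. Set $f^t_a=\kappa(f_a)|x|^2/2+\scalar{c^t(a),x}+b^t(a)$.

In both cases, the linear map $a\mapsto f^t_a$ determines a system with $f^t_q=0$, and $B(f^t_a,f^t_a)=B_t(a)$. For $t>0$ this map is injective, so (1) holds. For (2), put $Ta^m=e_m$ if $\sigma_m=0$ and $Ta^m=0$ otherwise, and extend $T$ to $E$ in the same way as $c^t$. If $f_a=0$, then $a$ lies in the span of the $a^m$ with $\sigma_m=0$, and $|Ta|^2=\|a\|^2=|a|^2/2$. Finally, applying the construction to $f^{t_0}$, with the same $a^m$ and $e_m$, gives the family in (3).
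\end{proof}

By Lemma \ref{lem:cont}, for small $t$ the system $f^t$ is non-degenerate, and $\Sigma^t_{ij}$ is empty unless $i,j$ touch for $f$. We now estimate the interfaces with $w_{ij}\ne1$, all of which are empty at $t=0$. We will use that at any point of $\Sigma^t_{ij}$:
\begin{equation}\label{eq:approx}
|f_{ij}|\le C\sqrt t~,\qquad f_l-f_i\ge-C\sqrt t\quad\forall l~.
\end{equation}

\begin{lem}\label{lem:new-tan}
If $\{i,j\}$ is short and not transversal, then $|\Sigma^t_{ij}|=o(t^{(d-1)/2})$ as $t\to0$.
\end{lem}

\begin{proof}
As $t\to0$, the set $\Sigma^t_{ij}$ accumulates only at the finitely many points $p$ with $i,j\in I(p)$. For such a point, take $J$ and $\delta$ from Lemma \ref{lem:tan}. Then (\ref{eq:mid-tan}) reads $\sum\lambda_l(f_l-f_i)+\beta\omega_p=-f_{ij}/2$. Together with (\ref{eq:approx}), this shows that on $\Sigma^t_{ij}$:
\[
\omega_p\le C\sqrt t~,\qquad |f_l-f_i|\le C\sqrt t\quad\forall l\in J~.
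\]
Choose coordinates $x_1,\dots,x_n$ centered at $p$ such that $x_1=f_{ij}$ and $x_2,\dots,x_\delta$ are among the $f_l-f_i$, $l\in J$. Then $\Sigma^t_{ij}$ lies in a graph of bounded slope over the variables $x_2,\dots,x_n$. On it $x_2,\dots,x_\delta$ are $O(t^{1/2})$, and the remaining variables are $O(t^{1/4})$. So $|\Sigma^t_{ij}|\le Ct^{(\delta-1)/2+(n-\delta)/4}$, where $d\le\delta<n$.
\end{proof}

\begin{lem}\label{lem:new-trans}
Let $P_I$ be a transversal polytope of dimension $\delta$ which is not a simplex. There is a constant $m_I>0$ such that, for every diagonal $\{i,j\}$ of $P_I$:
\[
|\Sigma^t_{ij}|=\big(m_IA_{ij}(P_I)+o(1)\big)\,t^{(\delta-1)/2}\qquad\text{as }t\to0~.
\]
\end{lem}

\begin{proof}
Let $h=(h_1,\dots,h_\delta)$ be a $B$-orthonormal basis of $L_I$. Then $f_l-f_{l'}=\scalar{v_l-v_{l'},h}$ for $l,l'\in I$, where the $v_l\in\R^\delta$ are the vertices of an isometric copy of $P_I$. The set $Z=\{h=0\}$ is a sphere or an affine subspace of codimension $\delta\le q-2\le n-1$, and is therefore connected. By (\ref{eq:H}), the gradients $\nabla h_m$ form an orthonormal normal frame along $Z$. The set $U=\{p:I(p)=I\}$ is a non-empty bounded open subset of $Z$.

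Since $\{i,j\}$ is a diagonal, $(f_i+f_j)/2$ is a convex combination of the $f_l$, $l\in I$, with all coefficients positive. As in the previous proof, (\ref{eq:approx}) gives $|h|\le C\sqrt t$ on $\Sigma^t_{ij}$. For small $t$, the points of $\Sigma^t_{ij}$ thus have the form:
\[
x=\exp_p\Big(\sqrt t\sum_mz_m\nabla h_m(p)\Big)~,
\]
with $p$ in a bounded part of $Z$ and $|z|\le C$. Define $b(p)\in\R^q$ by $b_q(p)=0$ and $\sum_la_lb_l(p)=\scalar{Ta,p}$ for $a\in E$. By Lemma \ref{lem:path}(2), we have in $C^1$ as functions of $(p,z)$:
\begin{align*}
t^{-1/2}f^t_{li}(x)&\to\scalar{v_l-v_i,z}+b_l(p)-b_i(p)&&(l\in I)~,\\
f^t_{li}(x)&\to f_{li}(p)&&(l\notin I)~.
\end{align*}
Taking $l=j$, we see that in these coordinates $\{f^t_{ij}=0\}$ converges in $C^1$ to a bundle of hyperplanes over $Z$. Its area element in $M$ is $t^{(\delta-1)/2}(1+o(1))$ times the product of the area elements of $Z$ and of the hyperplane.

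For $l\ne i,j$, the limit above vanishes only on a null subset of this bundle. For $l\in I$ this is because $v_i,v_j,v_l$ are not collinear. For $l\notin I$ it is because $f_{li}$ is analytic on $Z$ and positive on $U$. By dominated convergence:
\begin{equation}\label{eq:limit}
t^{-(\delta-1)/2}|\Sigma^t_{ij}|\to\int_U\alpha_{ij}(b(p))\,dp~.
\end{equation}

Now $b(p)$ is a linear function of the projection $p_Y$ of $p$ onto $Y$, and $U$ is invariant under $O(Y)$. By the homogeneity of $\alpha_{ij}$, the limit (\ref{eq:limit}) is a positive dimensional constant times:
\[
\int_U|p_Y|^{\delta-1}dp\;\cdot\;\mathbb E\,\alpha_{ij}(b(\Gamma_Y))~,
\]
where $\Gamma_Y$ is a standard Gaussian vector in $Y$. The first factor is positive: if $y(p)=0$ at some $p\in U$, then $\nabla y(p)$ is a unit vector tangent to $Z$, by (\ref{eq:H}) and (\ref{eq:y}).

As for the second factor, $\alpha_{ij}(b)$ depends only on the numbers $\sum_la_lb_l$, where $a$ ranges over the affine dependencies of $(v_l)_{l\in I}$. These are the $a\in E$ supported on $I$ with $f_a=0$. For them, $\scalar{Ta,\Gamma_Y}$ has variance $|a|^2/2$ by Lemma \ref{lem:path}(2). So these numbers have the same joint law for $b(\Gamma_Y)$ as for $\Gamma/\sqrt2$, and the second factor equals $2^{-(\delta-1)/2}A_{ij}(P_I)$.
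\end{proof}

\subsection{Proof of Theorem \ref{thm:main2}}

Write $w_{ij}(t)$ and $\Omega^t$ for the weights and the cells of $f^t$.

\begin{prop}\label{prop:open}
For all sufficiently small $t>0$, the system $f^t$ is minimizing and $V(\Omega^t)=V(\Omega)$.
\end{prop}

\begin{proof}
By Lemma \ref{lem:path}(1), $2w_{ij}(t)w_{ij}'(t)=(1-w_{ij}(t)^2)/(1-t)$. Theorem \ref{thm:var}(2) and continuity at $t=0$ give:
\begin{equation}\label{eq:F}
\F(f^t)=\F(f)-\int_0^t\frac{D(s)}{2(1-s)}\,ds~,\qquad D(s):=\sum_{i<j}\Big(w_{ij}(s)-\frac1{w_{ij}(s)}\Big)|\Sigma^s_{ij}|~.
\end{equation}

Let $\psi_a$ be the time-one flow of the field $X_a$ from Lemma \ref{lem:index}, and define:
\[
\Psi(t,a):=\sum_{i<j}w_{ij}(t)\,|\psi_a\Sigma^t_{ij}|-(n-1)\sum_{i<q}\kappa_i|\psi_a\Omega^t_i|~.
\]
Both $\Psi$ and $V(\psi_a\Omega^t)$ are smooth in $a$. By Lemma \ref{lem:cont}, they and their derivatives in $a$ are jointly continuous in $(t,a)$. By Theorem \ref{thm:var}(1), $a=0$ is a critical point of $\Psi(t,\cdot)$ for every small $t$. By Lemma \ref{lem:index}, the Hessian in $a$ is negative definite at $(0,0)$. Hence there is an $\eps>0$ such that, for small $t$ and $a$:
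\begin{equation}\label{eq:Psi}
\Psi(t,a)\le\F(f^t)-\eps|a|^2~.
\end{equation}
Lemma \ref{lem:index} and the implicit function theorem also provide $a(t)\to0$ with $V(\psi_{a(t)}\Omega^t)=V(\Omega)$.

Since $\Omega$ is minimizing, $\Per(\Omega)\le\sum_{i<j}|\psi_{a(t)}\Sigma^t_{ij}|$. Since its non-empty interfaces have weight $1$, $\F(f)=\Per(\Omega)-(n-1)\sum_{i<q}\kappa_i|\Omega_i|$. Combining these facts with (\ref{eq:F}) and (\ref{eq:Psi}), we obtain:
\begin{equation}\label{eq:key}
\eps|a(t)|^2+\sum_{i<j}(w_{ij}(t)-1)\,|\psi_{a(t)}\Sigma^t_{ij}|+\int_0^t\frac{D(s)}{2(1-s)}\,ds\ \le\ 0~.
\end{equation}
Pairs with $w_{ij}=1$ have $w_{ij}(t)\equiv1$, and contribute nothing here.

Suppose that $d<\infty$. A transversal pair with $w_{ij}\ne1$ is a diagonal of a unique transversal polytope $P_I$. Indeed, $I$ must index the smallest face of $\conv\{f_1,\dots,f_q\}\subset\cH$ containing $f_i$ and $f_j$. This polytope is not a simplex, so its dimension is at least $d$. By Lemmas \ref{lem:new-tan} and \ref{lem:new-trans}, a short pair has $|\Sigma^t_{ij}|=o(t^{(d-1)/2})$ unless it is a diagonal of a transversal polytope of dimension exactly $d$. Pairs with $w_{ij}>1$ contribute non-negative terms. Therefore:
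\[
\liminf_{t\to0}\frac{D(t)}{t^{(d-1)/2}}\ \ge\ \sum_Im_I\sum_{\text{diagonals of }P_I}\Big(w_{ij}-\frac1{w_{ij}}\Big)A_{ij}(P_I)~,
\]
where $P_I$ runs over the transversal polytopes of dimension $d$ which are not simplices. These are deltatopes, so the right-hand side is positive by Proposition \ref{prop:delta}. As $|\psi_{a(t)}\Sigma^t_{ij}|=(1+o(1))|\Sigma^t_{ij}|$, the same reasoning applies to the middle term of (\ref{eq:key}), with $w_{ij}-1$ in place of $w_{ij}-1/w_{ij}$. The last two terms of (\ref{eq:key}) are then strictly positive for small $t>0$, which is impossible.

So $d=\infty$. All transversal pairs then have $w_{ij}=1$, and by Lemma \ref{lem:tan} there are no short pairs. Every term in (\ref{eq:key}) is now non-negative, and must vanish. Thus $a(t)=0$, and $\Sigma^t_{ij}$ has zero area, hence is empty, unless $w_{ij}(t)=1$. Moreover $\F(f^t)=\F(f)$. It follows that $\Omega^t$ has the same volume and the same perimeter as $\Omega$.
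\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main2}]
Let $t_0$ be the supremum of those $\tau\in[0,1]$ such that $f^t$ is minimizing and $V(\Omega^t)=V(\Omega)$ for all $t\le\tau$. By Proposition \ref{prop:open}, $t_0>0$.

The functions $f^{t_0}_{ij}$ are non-zero, so their zero sets are null, and the cells $\Omega^t_i$ converge in measure to $\Omega^{t_0}_i$ as $t\uparrow t_0$. Thus $V(\Omega^{t_0})=V(\Omega)$, and by lower semi-continuity of the perimeter, $\Omega^{t_0}$ is a minimizing cluster. Suppose that $p\in\Sigma^{t_0}_{ij}$. By (\ref{eq:distinct}), $\nabla f^{t_0}_{ij}(p)\ne0$, and so $\Sigma^t_{ij}\ne\emptyset$ for some $t<t_0$. For this $t$ we have $(1-t)B(f_{ij},f_{ij})+t=1$. We conclude that:
\begin{equation}\label{eq:closed}
\Sigma^{t_0}_{ij}\ne\emptyset\quad\Longrightarrow\quad B(f^t_{ij},f^t_{ij})=1\ \text{ for all }t\in[0,1]~.
\end{equation}
In particular, $f^{t_0}$ is a minimizing system.

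If $t_0<1$, then by Lemma \ref{lem:path}(3) we may apply Proposition \ref{prop:open} to $f^{t_0}$, contradicting the definition of $t_0$. So $t_0=1$. The system $f^1$ has $B(f^1_{ij},f^1_{ij})=1$ for all $i\ne j$, so it defines a standard bubble, and all of its interfaces are non-empty. By (\ref{eq:closed}), $B(f_{ij},f_{ij})=1$ for all $i\ne j$. This proves Theorem \ref{thm:main2}, and with it Theorem \ref{thm:main}.
\end{proof}

\begin{rem}
The exclusion of the case $d<\infty$ does not conflict with the minimality of Brakke's cones. Opening such a cone by a compactly supported variation incurs a cut-off cost. The first-order part of our deformation is a Jacobi field of the entire cluster, and no cut-off is needed.
\end{rem}

\begin{thebibliography}{99}
\small

\bibitem{Almgren} F.~J. Almgren, Jr. Existence and regularity almost everywhere of solutions to elliptic variational problems with constraints. \emph{Mem. Amer. Math. Soc.}, 4(165), 1976.

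\bibitem{BKL} P.~Bizeul, B.~Klartag and J.~Lehec. Presenting a proof of the Kannan--Lov\'asz--Simonovits conjecture. arXiv:2610.05474, 2026.

\bibitem{Blind} R.~Blind. Konvexe Polytope mit kongruenten regul\"aren $(n-1)$-Seiten im $\R^n$ ($n\ge4$). \emph{Comment. Math. Helv.}, 54:304--308, 1979.

\bibitem{Brakke} K.~A. Brakke. Minimal cones on hypercubes. \emph{J. Geom. Anal.}, 1:329--338, 1991.

\bibitem{CES} M.~Colombo, N.~Edelen and L.~Spolaor. The singular set of minimal surfaces near polyhedral cones. \emph{J. Differential Geom.}, 120:411--503, 2022.

\bibitem{Foisy} J.~Foisy, M.~Alfaro, J.~Brock, N.~Hodges and J.~Zimba. The standard double soap bubble in $\R^2$ uniquely minimizes perimeter. \emph{Pacific J. Math.}, 159:47--59, 1993.

\bibitem{HMRR} M.~Hutchings, F.~Morgan, M.~Ritor\'e and A.~Ros. Proof of the double bubble conjecture. \emph{Ann. of Math.}, 155:459--489, 2002.

\bibitem{KM} A.~V. Kolesnikov and E.~Milman. Brascamp--Lieb-type inequalities on weighted Riemannian manifolds with boundary. \emph{J. Geom. Anal.}, 27:1680--1702, 2017.

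\bibitem{Lawlor} G.~R. Lawlor. Perimeter-minimizing triple bubbles in the plane and the 2-sphere. \emph{Anal. Geom. Metr. Spaces}, 7:45--61, 2019.

\bibitem{LawlorMorgan} G.~R. Lawlor and F.~Morgan. Paired calibrations applied to soap films, immiscible fluids, and surfaces or networks minimizing other norms. \emph{Pacific J. Math.}, 166:55--83, 1994.

\bibitem{Maggi} F.~Maggi. \emph{Sets of Finite Perimeter and Geometric Variational Problems}. Cambridge University Press, 2012.

\bibitem{Masters} J.~D. Masters. The perimeter-minimizing enclosure of two areas in $S^2$. \emph{Real Anal. Exchange}, 22:645--654, 1996/97.

\bibitem{MNGauss} E.~Milman and J.~Neeman. The Gaussian double-bubble and multi-bubble conjectures. \emph{Ann. of Math.}, 195:89--206, 2022.

\bibitem{MNStructure} E.~Milman and J.~Neeman. The structure of isoperimetric bubbles on $\R^n$ and $\Sp^n$. \emph{Acta Math.}, 234:71--188, 2025.

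\bibitem{MNPlateau} E.~Milman and J.~Neeman. Plateau bubbles and the quintuple bubble theorem on $\Sp^n$. arXiv:2307.08164, 2023.

\bibitem{MilmanXu} E.~Milman and B.~Xu. Standard bubbles (and other M\"obius-flat partitions) on model spaces are stable. arXiv:2504.11185, 2025.

\bibitem{Montesinos} A.~Montesinos Amilibia. Existence and uniqueness of standard bubble clusters of given volumes in $\R^N$. \emph{Asian J. Math.}, 5:25--31, 2001.

\bibitem{LogBM} OpenAI. The logarithmic Brunn--Minkowski conjecture. Preprint, github.com/openai/math, 2026.

\bibitem{Reichardt} B.~W. Reichardt. Proof of the double bubble conjecture in $\R^n$. \emph{J. Geom. Anal.}, 18:172--191, 2008.

\bibitem{Reilly} R.~C. Reilly. Applications of the Hessian operator in a Riemannian manifold. \emph{Indiana Univ. Math. J.}, 26:459--472, 1977.

\bibitem{SullivanDelta} J.~M. Sullivan. Convex deltatopes in all dimensions, and polyhedral soap films. Preprint, 1994.

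\bibitem{SullivanMorgan} J.~M. Sullivan and F.~Morgan. Open problems in soap bubble geometry. \emph{Internat. J. Math.}, 7:833--842, 1996.

\bibitem{Taylor} J.~E. Taylor. The structure of singularities in soap-bubble-like and soap-film-like minimal surfaces. \emph{Ann. of Math.}, 103:489--539, 1976.

\bibitem{Wichiramala} W.~Wichiramala. Proof of the planar triple bubble conjecture. \emph{J. Reine Angew. Math.}, 567:1--49, 2004.

\end{thebibliography}
\end{document}
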